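\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thrm]{Definition}

\def\Aut{{\rm Aut}}
\def\Cay{{\rm Cay}}
\def\core{{\rm core}}
\def\len{{\rm len}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\eps{\varepsilon}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fy{{\mathfrak y}}

\title[Recognising Cayley graphs]{Recognising Cayley graphs in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $\eps>0$, one can decide in time $O(2^{n^\eps})$ whether a graph or digraph of order $n$ is a Cayley graph, and find all of its representations as a Cayley graph. Thus the recognition of Cayley graphs is not NP-complete unless the Exponential Time Hypothesis fails. It also follows that a $2$-closed group of degree $n$ has at most $2^{n^{o(1)}}$ conjugacy classes of regular subgroups.
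\end{abstract}

\maketitle

\section{Introduction}

In 1958 Sabidussi \cite{Sabidussi} observed that a graph is a Cayley graph exactly when its automorphism group has a regular subgroup. Babai \cite{Babai1977} later showed that the essentially different ways of writing it as a Cayley graph correspond to the conjugacy classes of such subgroups. Neither result tells us how to find a regular subgroup, and this leaves the following question:
\begin{center}
{\it How hard is it to decide whether a given graph is a Cayley graph?\\ In particular, is this problem NP-complete?}
\end{center}
This is the {\bf Cayley graph recognition problem}. It clearly lies in NP. Nedela and Ponomarenko \cite{NP} and Ryabov \cite{Ryabov} state it for a prescribed group, along with the harder problem of finding all Cayley representations over that group, and it is remarked in \cite{NP} that little is known about its complexity. Babai's isomorphism test \cite{Babai2016} produces the automorphism group in quasipolynomial time, but this does not answer the question, since that group may have exponential order.

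The cyclic case is well understood.

\begin{thrm}[Muzychuk \cite{Muzychuk}; Evdokimov and Ponomarenko \cite{EP}]\label{cyclic}
A permutation group of degree $n$ has at most $\varphi(n)$ conjugacy classes of regular cyclic subgroups. Circulant graphs can be recognised in polynomial time.
\end{thrm}

Muzychuk and Ponomarenko \cite{MP} showed that these classes can be found in polynomial time. Polynomial algorithms are also known for abelian groups of order $4p$ \cite{NP}, for $\Z_p\times\Z_{p^k}$ with $p\in\{2,3\}$ \cite{Ryabov}, and for the much easier problem in which the edges are already coloured by the generators \cite{BFGMR}. We know of no earlier subexponential algorithm for the general problem.

Our first main result (Corollary~\ref{recognition}) is that Cayley graphs and digraphs of order $n$ can be recognised in time $O(2^{n^\eps})$ for every $\eps>0$. So if the problem were NP-complete, every problem in NP would have algorithms of this kind, contrary to the Exponential Time Hypothesis \cite{IP}. Within the same time we can list all Cayley representations over any prescribed group (Corollary~\ref{representations}).

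Our second main result (Corollary~\ref{classes}) is a counterpart of the first half of Theorem~\ref{cyclic} for arbitrary regular subgroups: a $2$-closed group of degree $n$ has at most $2^{n^{o(1)}}$ conjugacy classes of them. We show in Section~\ref{sec:notclosed} that this is far from true for transitive groups in general.

Both results come from Theorem~\ref{main}. The idea is to conjugate an unknown regular subgroup into a standard position, guess a small part of it, and deduce the rest. After passing to a suitable subnormal subgroup of the automorphism group, we find that the part of its action shared by two neighbouring orbits is almost always nilpotent of bounded class. The deduction then amounts to solving equations in two unknowns over nilpotent groups, and in Section~\ref{sec:equations} we prove that such systems are highly redundant.

The proof uses the classification of finite simple groups. It also uses a compactness argument, so we obtain no explicit estimate for the term $o(1)$.

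\section{Preliminaries}

Groups act on the left, $S_\Omega$ is the symmetric group on $\Omega$, and $\gamma_i(K)$ is the $i$th term of the lower central series of $K$. Logarithms are to base $2$, and $\ell=\log n$. All asymptotic notation refers to $n\to\infty$, and $n$ is tacitly assumed to be large. A quantity is {\bf quasipolynomial} if it is at most $2^{\ell^{O(1)}}$.

A {\bf base} of $M\le S_\Delta$ is a nonempty subset of $\Delta$ with trivial pointwise stabiliser, and $b(M)$ is the least size of a base. Thus $|M|\le|\Delta|^{b(M)}$ and $b(M)\le\max\{1,\log|M|\}$.

\begin{defin}
For a subset $C$ of a group $R$, the {\bf Cayley digraph} $\Cay(R,C)$ has vertex set $R$ and arcs $(x,xs)$, where $x\in R$ and $s\in C$. We call $s$ the {\bf label} of this arc.
\end{defin}

\begin{defin}
The {\bf orbitals} of $G\le S_\Omega$ are its orbits on $\Omega\times\Omega$. The group $G$ is {\bf $2$-closed} if it contains every permutation that preserves each of its orbitals.
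\end{defin}

\begin{defin}\label{embedding}
Let $G\le S_\Omega$ be transitive of degree $n$, and let $R$ be a group of order $n$. A {\bf regular embedding} is a pair $(\rho,\alpha)$, where $\rho$ is an isomorphism from $R$ onto a regular subgroup of $G$ and $\alpha\in\Omega$. We write $\phi(x)=\rho(x)\alpha$. The {\bf colouring} of the embedding sends $s\in R$ to the orbital $c(s)$ containing $(\alpha,\phi(s))$.
\end{defin}

Note that $(\phi(x),\phi(xs))\in c(s)$ for all $x$, and that each {\bf conjugate} $(g\rho g^{-1},g\alpha)$, $g\in G$, has the same colouring.

\begin{thrm}[Mar\'oti, \cite{Maroti}]\label{maroti}
A primitive group of degree $v$ has order less than $v^{1+\log v}$, or is one of four Mathieu groups, or lies between $A_m^r$ and $S_m\wr S_r$ in the product action on $r$-tuples of $k$-subsets of an $m$-set, where $v=\binom mk^r$.
\end{thrm}

For a group $L$, let $I_L$ be the augmentation ideal of $\Z L$, and let $D_m(L)=L\cap(1+I_L^m)$ be the $m$th {\bf dimension subgroup}. For the next theorem see \cite{Sjogren,MikPassi} and \cite[Chapter 6]{Segal}.

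\begin{thrm}\label{classical}
Let $L$ be nilpotent of class at most $c$.
\begin{enumerate}
\item\label{sjogren} {\rm(Sjogren)} The exponent of $D_{c+1}(L)$ is bounded in terms of $c$.
\item\label{jennings} {\rm(Jennings)} If $L$ is a finite $p$-group, then $D_m(L)=1$ for some $m$ bounded in terms of $c$ and the exponent of $L$.
\item\label{malcev} {\rm(Mal'cev)} A product of $k^{c(c+1)/2}$th powers in $L$ is a $k$th power.
\item\label{magnus} {\rm(Magnus, Witt)} If $F$ is free nilpotent of class $c$, then $\Z F/I_F^{c+1}=\Z\oplus\fa$ is a free associative ring truncated above degree $c$. The group $F$ embeds in $1+\fa$, and $\gamma_i(F)/\gamma_{i+1}(F)$ embeds as a direct summand of $\fa^i/\fa^{i+1}$.
\end{enumerate}
\end{thrm}

Permutation groups are given by generators and abstract groups by multiplication tables. We use freely the polynomial algorithms for orders, blocks, pointwise stabilisers, elements with a prescribed restriction, lower central and chief series, and natural actions of alternating composition factors; see \cite{Seress,Kantor}.

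\section{Equations over nilpotent groups}\label{sec:equations}

The aim of this section is Proposition~\ref{redundant}. We first need to linearise nilpotent groups. The following statement was conjectured by Plotkin, and a sharp form of it appears in the recent preprint \cite{Plotkin}. We include a short proof of what we need.

\begin{lem}\label{plotkin}
For every $c$ there is an $m$ such that $D_m(L)=1$ for all finite nilpotent groups $L$ of class at most $c$.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $c$. We may assume that $L$ is a $p$-group and that $D_{c+1}(L)$ has exponent $p^k>1$. By Theorem~\ref{classical}\eqref{sjogren}, $p^k$ is bounded. Write $L=F/Y$ with $F\le1+\fa$ free nilpotent of class $c$ and finite rank. Let $\fy$ be the ideal generated by $Y-1$, so that $Y^+=F\cap(1+\fy)$ is the preimage of $D_{c+1}(L)$. Set $F_a=F\cap(1+p^a\fa)$.

By Theorem~\ref{classical}\eqref{magnus}, an element of $\gamma_i(F)\cap F_a$ has the form $u^{p^a}g'$ with $g'\in\gamma_{i+1}(F)\cap F_{a-c}$. So each $g\in F_a$ is a product of $p^{a-c^2}$th powers, and by Theorem~\ref{classical}\eqref{malcev} we can fix a bounded $a>k$ such that $g=h^{p^k}$ for some $h\in F$. If $g\in1+p^a\fy$, then $h=\sum_j\binom{p^{-k}}{j}(g-1)^j$ lies in $Y^+$. Hence
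\begin{equation}\label{deep}
F\cap(1+p^a\fy)\le Y.
\end{equation}

Put $b=p^a$ and consider the integer-valued polynomial
\[
\tau(t)=\sum_{u=0}^{b-1}u\binom{t-u-1}{b-1}^{p^{a+b}}.
\]
By Lucas' theorem, $\tau(t)\equiv t\pmod{p^a}$. If $t\equiv t'\pmod{p^r}$ with $r\ge b$, then the binomial coefficients at $t$ and $t'$ agree modulo $p^{r-b+1}$, so $\tau(t)\equiv\tau(t')\pmod{p^{r+a}}$. As $\fa/\fy$ is a finite $p$-group, $\fa$ has a basis of which suitable $p$-power multiples form a basis of $\fy$. Define $\tau(g)\in1+\fa$ by applying $\tau$ to the coordinates of $g-1$ in this basis, and set $\Theta(g)=\tau(g)^{-1}g\in1+p^a\fa$. For $z\in Y^+\cap F_b$ we have $\tau(gz)\equiv\tau(g)$ modulo $p^a\fy$, and therefore
\begin{equation}\label{theta}
\Theta(gz)\equiv\Theta(g)z\equiv\Theta(g)+(z-1)\pmod{p^a\fy}.
\end{equation}
The map $z\mapsto z-1+p^a\fy$ is a homomorphism on $Y^+\cap F_b$. Thus $J=\{y-1:y\in Y\cap F_b\}+p^a\fy$ is an additive group, and by \eqref{deep} an element $z\in Y^+\cap F_b$ satisfies $z-1\in J$ if and only if $z\in Y$.

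Next we construct $\nu\colon F\to F$, given by polynomials of bounded degree in the coefficients of $g$, such that $\nu(g)\in gY$ and $\nu(g)F_b$ depends only on $gYF_b$. List the ideals $p^i\fa^j+p^{i+1}\fa$, for $0\le i<b$ and $1\le j\le c$, in decreasing order as $\fb_0,\dots,\fb_{bc-1}$. Let $\fb_{bc}=p^b\fa$ and $P_t=F\cap(1+\fb_t)$. Fix $t$, with corresponding pair $(i,j)$, and let $\delta(g)$ be the vector over $\F_p$ of $i$th $p$-adic digits of the coefficients of degree $j$ in $g$. For $h\in P_t$ we have $\delta(gh)=\delta(g)+\delta(h)$, and $\delta(h)=0$ exactly when $h\in P_{t+1}$. Choose $y_1,\dots,y_r\in Y\cap P_t$ mapping to a basis of $\delta(Y\cap P_t)$, and a projection onto this subspace. The $i$th digit of $w$ is $\binom{w}{p^i}$ modulo $p$, so the coordinates of the projection of $\delta(g)$ lift to integer-valued polynomials $\xi_1(g),\dots,\xi_r(g)$ of bounded degree. Set
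\[
\nu_t(g)=g\,y_1^{-\xi_1(g)}\cdots y_r^{-\xi_r(g)}.
\]
This has bounded degree because $\fa^{c+1}=0$, and $\delta(\nu_t(g))$ projects to zero. If $g^{-1}g'$ lies in $P_t\cap YF_b=(P_t\cap Y)F_b$, it follows that $\nu_t(g)^{-1}\nu_t(g')\in P_{t+1}\cap YF_b$. So we may take for $\nu$ the composite of the maps $\nu_t$.

Let $f=\Theta\circ\nu$. If $z\in Y^+\cap YF_b$, then $\nu(g)^{-1}\nu(gz)\in zY\cap F_b$, so by \eqref{theta} we have $f(gz)\equiv f(g)\pmod J$ if and only if $z\in Y$. In particular, $f$ modulo $J$ is a function on $L$. Give weight $j$ to the coefficients of degree $j$. Passing from a polynomial $f(g)$ to $f(gh)-f(g)$ lowers its weighted degree, so the linear extension of $f$ vanishes on $I_F^m$ for some bounded $m>c$. By Theorem~\ref{classical}\eqref{jennings} we may also assume that $D_m(F/YF_b)=1$. Now if $zY\in D_m(L)$, then $z\in Y^+\cap YF_b$ and $f(z)\equiv f(1)\pmod J$, whence $z\in Y$.
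\end{proof}

When all the groups involved have order $2$, the next result follows from the lower bound for two-query locally decodable codes in \cite{GKST}. Larger alphabets behave quite differently; see \cite{DG}. Our proof differentiates a vanishing polynomial, in the manner of \cite{GK}.

\begin{prop}\label{redundant}
Consider a graph on at most $n$ vertices whose edges are partitioned into matchings $E_j$. Attach to each vertex $x$ a nilpotent group $H_x$ of class $O(1)$ with $\log|H_x|\le n^{o(1)}$, and to each edge $e=xy$ a subdirect product $D_e\le H_x\times H_y$. Suppose that for each $j$ there is $h^j\in\prod_xH_x$ such that, for every edge $e=xy$,
\[
(h^j_x,h^j_y)\in D_e\quad\text{if and only if}\quad e\notin E_j.
\]
Then the average degree of the graph is at most $n^{o(1)}$.
\end{prop}

\begin{proof}
Suppose that the average degree is at least $n^{2\eta}$ for a constant $\eta>0$ and infinitely many $n$. Take $m$ from Lemma~\ref{plotkin} and let $A_x=I_{H_x}/I_{H_x}^m$. Each $I_{H_x}^i/I_{H_x}^{i+1}$ is a quotient of the $i$th tensor power of $H_x/H_x'$, so $\log|A_x|\le\lambda$ for an integer $\lambda=n^{o(1)}$. By Goursat's lemma, $D_e$ is the fibre product of $H_x$ and $H_y$ over a common quotient $L$. Both $A_x$ and $A_y$ map onto $I_L/I_L^m$, and by Lemma~\ref{plotkin} the elements $h_x^j-1$ and $h_y^j-1$ have the same image exactly when $e\notin E_j$. Choose a homomorphism $I_L/I_L^m\to\Q/\Z$ that sends the one nonzero difference to $1/p$ for some prime $p$. At most $\lambda$ primes occur at any vertex, since they divide $|A_x|$. So we may pass to a subgraph of average degree at least $n^{2\eta}/\lambda$ on which $p$ is constant.

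Fix $\lambda$ generators of $A_x$, and represent $h_x^j-1$ by $a_{j,x}\in\Z^\lambda$. The homomorphism $A_x\to\Q/\Z$ belonging to $e$ has the form $a\mapsto\langle u_{e,x},a\rangle/|A_x|$, where $u_{e,x}\in\{0,\dots,2^\lambda\}^\lambda$. Put $z_j(e,x)=p\langle u_{e,x},a_{j,x}\rangle/|A_x|$. Then for $e=xy$,
\begin{equation}\label{signal}
z_j(e,y)-z_j(e,x)\text{ is an integer, divisible by $p$ exactly when $e\notin E_j$.}
\end{equation}

Let $r=\lceil2/\eta\rceil$, and let $v_{e,x}\in\Z^w$ list the monomials of degree at most $r$ in $u_{e,x}$, so that $w=n^{o(1)}$. By Hadamard's inequality, a subgroup generated by some of these vectors has index at most $(w2^{\lambda r})^w$ in its saturation. Hence chains of such subgroups have length at most some $\sigma=n^{o(1)}$, and there are at most $(n+1)^\sigma$ such subgroups at each vertex. Let $\Lambda_x$ be generated by all the vectors $v_{e,x}$ at $x$. As long as some $\Lambda_x$ can be made smaller by deleting at most $n^{3\eta/2}$ edges at $x$, delete them. This happens at most $\sigma$ times for each $x$, so some edges survive.

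Now distribute the indices $j$ at random among $t=\lceil n^\eta\rceil$ classes, and give each edge of $E_j$ the class of $j$. A proper subgroup of $\Lambda_x$ omits $v_{e,x}$ for more than $n^{3\eta/2}$ edges, and these lie in distinct matchings. Since $nt(n+1)^\sigma(1-1/t)^{n^{3\eta/2}}<1$, we can arrange that, at every vertex $x$, the edges of each single class generate $\Lambda_x$.

Let $Z(e,x)\in\Q^t$ be obtained by summing $z_j(e,x)$ over each class. If $Q$ is a rational polynomial of degree at most $r$, then for fixed $x$ the value $Q(Z(e,x))$ is a linear function of $v_{e,x}$. This has two consequences. First, the maximum $\|Q\|$ of the $p$-adic absolute values $|Q(Z(e,x))|_p$ is attained in every class of edges. Second, as $\binom tr>nw$, there is a nonzero multilinear polynomial $P$ of degree at most $r$ with $\|P\|=0$.

For $J\subseteq\{1,\dots,t\}$ let $\partial_J$ be the corresponding mixed derivative. Let $\mu=\max_J\|\partial_JP\|>0$, and take a minimal $J$ attaining this maximum. Choose $k\in J$ and set $Q=\partial_{J\setminus\{k\}}P$, so that $\|Q\|<\mu$. There is an edge $e=xy$ of class $k$ with $|\partial_kQ(Z(e,x))|_p=\mu$. By \eqref{signal}, the vector $\Delta=Z(e,y)-Z(e,x)$ is integral, and $\Delta_k$ is its only entry prime to $p$. In
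\[
Q(Z(e,y))-Q(Z(e,x))=\sum_{J'\ne\emptyset}\partial_{J'}Q(Z(e,x))\prod_{i\in J'}\Delta_i,
\]
the term $J'=\{k\}$ has absolute value $\mu$ and all the others are smaller. This contradicts $\|Q\|<\mu$.
\end{proof}

\section{Some Tools}

Our first lemma implies that a transitive nilpotent group of bounded class has quasipolynomial order; compare \cite{CS}.

\begin{lem}\label{base}
Let $J,M\le S_\Delta$, where $J$ is transitive and $|\Delta|\le n$. Then $b(M)\le5\ell\,b([M,J])$.
\end{lem}

\begin{proof}
If a subgroup of $J$ has $t>1$ orbits, then at least $t-1$ of them are each moved by at least half of the elements of $J$. So adjoining one suitable element lowers the number of orbits by at least $(t-1)/4$. Hence $J$ has a transitive subgroup generated by a set $W$ of size at most $4\ell$. Let $B$ be a base of $[M,J]$. If $g\in M$ fixes $B\cup WB$ pointwise, then $g^{-1}w^{-1}gw$ fixes $B$ pointwise for each $w\in W$. So $g$ centralises a transitive group and has a fixed point, and $g=1$.
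\end{proof}

We say that a chief factor of $K$ {\bf occurs above} $N\unlhd K$ if it is $K$-isomorphic to a chief factor of $K/N$.

\begin{lem}\label{central}
Let $J$ and $J'$ be subnormal subgroups of a finite group $K=J'J$. A chief factor $V$ that occurs above both $\core_K(J)$ and $\core_K(J')$ is central.
\end{lem}

\begin{proof}
We first show, by induction on the length of a subnormal chain, that a subnormal subgroup $J$ fixes a nonidentity element of every chief factor $V$ above its core. Let $K_1\lhd K$ be the last proper term of the chain. If $V$ occurs above $K_1$, then $J$ centralises it. Otherwise we may take $V$ between $\core_K(J)=\bigcap_g\core_{K_1}(J^g)$ and $K_1$. A minimal nontrivial $K_1$-invariant subgroup of $V$ is then a chief factor of $K_1$ occurring above some $\core_{K_1}(J^g)$. By induction $J^g$, and hence $J$, fixes a nonidentity element of $V$.

Suppose that $V$ is an elementary abelian $p$-group, and let $v\ne0$ be fixed by $J$. By Clifford's theorem $V$ is semisimple for $J'$, so there is a nonzero $J'$-invariant linear map $V\to\F_p$. It is constant on the spanning set $Kv=J'v$, so it is $K$-invariant, and $V$ is central.

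Suppose that $V$ is nonabelian. A subnormal subgroup of $K/C_K(V)$ contains or centralises each simple factor of $V$, so each of $J$ and $J'$ centralises some factor. As $K=J'J$, the group $J'$ is also transitive on the factors. So $V$ is simple and is centralised by $K$, which is absurd.
\end{proof}

\begin{lem}\label{characters}
Let $\pi_1,\dots,\pi_t$ be irreducible constituents of a transitive permutation character of degree at most $n$. Suppose that no $\ker\pi_j$ contains an intersection of at most $2k$ kernels $\ker\pi_i$ with $i<j$. Then $t\le k(n^{1/k}+1)$.
\end{lem}

\begin{proof}
Let $V_j$ be a space of complex functions on the permutation domain that affords $\pi_j$. By transitivity it has no common zero, so it contains a function with no zeros. Take $k$ consecutive intervals of $\lfloor t/k\rfloor$ indices. Let $W_0$ be the space of constants, and let $W_i=\sum_jV_jW_{i-1}$, where $j$ runs over the $i$th interval and products are pointwise. Each summand is a submodule of dimension at least $\dim W_{i-1}$.

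If the summands for $j'<j$ had a common constituent, then $\langle\pi_j\chi,\pi_{j'}\chi'\rangle>0$ for products $\chi,\chi'$ of $i-1$ characters from earlier intervals. Then $\pi_j$ would be a constituent of $\pi_{j'}\chi'\overline\chi$, contrary to the hypothesis. So the sum is direct, and $\lfloor t/k\rfloor^k\le\dim W_k\le n$.
\end{proof}

From now on we use the notation of Definition~\ref{embedding}. Fix a maximal chain of block systems of $G$, and let $\Omega=B_0\supset\dots\supset B_h=\{\alpha\}$ be its blocks through $\alpha$, so $h\le\ell$. The blocks of the next system inside $B_j$ are the {\bf children} of $B_j$. The setwise stabiliser $G_{B_j}$ induces a primitive group $G_j$ on them. Let $U_0=G$, let $U_{j+1}$ be the kernel of $U_j$ on the children of $B_j$, and put $U=U_h$. Both $U_j$ and $U_{j+1}$ are normal in $G_{B_j}$. Thus $U$ is a subnormal subgroup of $G$ fixing $\alpha$, and by Theorem~\ref{maroti} a composition series from $G$ down to $U$ has length at most $\ell^4$.

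\begin{defin}
The {\bf frame} of $x\in R$ is the coset $\rho(x)U$. The {\bf type} of $P\subseteq R$ is the $G$-orbit of the tuple $(\rho(x)U)_{x\in P}$, and $U_P$ is the stabiliser of this tuple. We say that $A,B\subseteq R$ are {\bf independent over $P$} if $U_P=U_{P\cup A}U_{P\cup B}$.
\end{defin}

The group $U_P$ is subnormal in $G$, and it is the pointwise stabiliser of a set of blocks, so we can compute with frames and types in polynomial time. The type of $P$ gives the type of every translate $xP$, by renaming the coordinates. Write $\len(A/P)$ for the length of a composition series from $U_P$ down to $U_{P\cup A}$.

\begin{lem}\label{types}
Let $A,B,P\subseteq R$.
\begin{enumerate}
\item\label{drop} We have $\len(A/P\cup B)\le\len(A/P)\le|A|\ell^4$. The first inequality is strict unless $A$ and $B$ are independent over $P$.
\item\label{glue} Given the types of $A\cup P$ and $P\cup B$, we can test whether $A$ and $B$ are independent over $P$, and if so find the type of $A\cup P\cup B$.
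\end{enumerate}
\end{lem}

\begin{proof}
When a composition series is intersected with a subnormal subgroup, each factor either survives or becomes trivial. This gives both inequalities. If all the factors from $U_P$ to $U_{P\cup A}$ survive in $U_{P\cup B}$, then comparing indices gives independence.

For \eqref{glue}, move the two given tuples so that they agree on $P$. They are then the images of the true tuples under elements $g_1,g_2$ with $g_1^{-1}g_2\in U_P$. A factorisation of $U_P$ is unaffected by conjugating one factor within $U_P$, so we can test independence using the stabilisers of the given tuples. If it holds, write $g_1^{-1}g_2=ab$ with $a\in U_{P\cup A}$ and $b\in U_{P\cup B}$. The union of the two tuples is the image of the true tuple under $g_1a=g_2b^{-1}$.
\end{proof}

The index of $U$ may be as large as $n!$. Nevertheless, frames have short descriptions once the regular subgroup has been suitably conjugated.

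\begin{lem}\label{conjugate}
Let $\emptyset\ne P\subseteq R$. After replacing $(\rho,\alpha)$ by a conjugate, the point $\alpha$ and the frames of the elements of $P$ can be computed in quasipolynomial time from $G$, $R$ and a string of $|P|\ell^{O(1)}$ bits.
\end{lem}

\begin{proof}
Fix a chief series of $G$. To each simple direct factor $A_m$, $m\ge7$, of each chief factor, attach its natural $m$-set, which we call an alphabet. As $\Aut(A_m)=S_m$, the group $G$ acts on the disjoint union of the alphabets.

Call $j$ large if $U_j\ne U_{j+1}$ and $|G_j|>2^{\ell^3}$. For such $j$, Theorem~\ref{maroti} gives $A_m^r\le G_j\le S_m\wr S_r$, with $m\ge7$ and $kr\le\ell$. The unique minimal normal subgroup $A_m^r$ of $G_j$ has the form $J/U_{j+1}$ with $J\le U_j$. Let $M$ be the last term of the chief series with $J\cap M\not\le U_{j+1}$, and let $M'$ be the next term. Then $J/U_{j+1}$ is $G_{B_j}$-isomorphic to $(J\cap M)M'/(U_{j+1}\cap M)M'$. This is a quotient of subnormal subgroups of $M/M'$, so it is $G_{B_j}$-isomorphic to a product of $r$ simple factors of $M/M'$. In this way the $r$ natural sets of $G_j$ are identified with $r$ alphabets.

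Let $D$ be the union of these alphabets over all large $j$. An element of $U_j$ that fixes $D$ pointwise lies in $U_{j+1}$ when $j$ is large. Hence the pointwise stabiliser of $D$ meets at most $2^{\ell^4}$ cosets of $U$, and it suffices to describe the restriction of $\rho(x)$ to $D$ for each $x\in P$.

For large $j$, each child of $B_j$ is a set of $kr$ letters, and the stabiliser of $B_j$ in $\rho(R)$ is transitive on the children. So $R$ has at most $\ell^2$ orbits on $\rho(R)D$. Subgroups of $R$ need at most $\ell$ generators, and so $\ell^{O(1)}$ bits describe an $R$-set $\Sigma$ that admits an isomorphism $\psi\colon\Sigma\to\rho(R)D$. The same is true of the preimages of the alphabets in $D$, each of which is a union of at most $\ell^2$ orbits of its stabiliser. Put $D_0=\psi^{-1}(D)$. As $\rho(x)=\psi x\psi^{-1}$ on $D$, it remains to describe $\psi$ on the $O(|P|\ell)$ preimages of alphabets that make up $D_0\cup PD_0$.

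We treat these in turn, starting with those from the highest chief factors. A simple factor induces the alternating group on its own alphabet, and its preimage in $G$ fixes every letter of the other alphabets in the same or higher chief factors. So by conjugating the embedding, which composes $\psi$ with an element of $G$, we can make the restriction under consideration one of two standard bijections onto its image, without changing the earlier restrictions. Naming the image and the bijection takes $O(\ell)$ bits. Finally we name the resulting point $\alpha$.
\end{proof}

\section{The Main Result}

Most of this section is devoted to the following statement.

\begin{prop}\label{step}
For each $\eps>0$ there is an algorithm, running in time $O(2^{n^\eps})$, with the following property for all large $n$. Let $c$ be the colouring of a regular embedding of $R$ in $G$, and let $\emptyset\ne S=S^{-1}\subseteq R\setminus\{1\}$. Then, given $G$, $R$, $S$ and a suitable string of at most $n^{6\eps}$ bits, the algorithm outputs the restriction of $c$ to a subset of $S$ of size at least $n^{-\eps}|S|$.
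\end{prop}

Put $d=|S|$. If $d<n^{2\eps}$, the string can simply list the values of $c$, so assume that $d\ge n^{2\eps}$. The algorithm uses the following notions.

\begin{defin}\label{tame}
Fix an integer $q$ and sets $T,A\subseteq R$ with $1\in A$. Put $K=U_T$, $N=\gamma_q(K)$ and $\Omega_x=K\phi(x)$. Let $H_x$ be the group induced by $K$ on the set of $N$-orbits in $\Omega_x$, and let $\mathbf u_x$ be the tuple of those orbits $N\phi(xa)$, $a\in A$, that lie in $\Omega_x$. We say that $x$ is {\bf anchored} if $H_x$ acts regularly on $K\mathbf u_x$. An arc $e=(x,y)$ is {\bf tame} if every $K$-orbit on $\Omega_x\times\Omega_y$ is invariant under $N\times N$. We write $D_e$ for the image of $K$ in $H_x\times H_y$.
\end{defin}

By Lemma~\ref{base}, $\log|H_x|\le\ell(5\ell)^q$.

The string specifies $q$, $T$, $A$, a set $I\subseteq S$, a list $\mathcal L$ of subsets of $R$, and a set $P^*\supseteq T$ together with the frames of its elements, as in Lemma~\ref{conjugate}. The conjugation in that lemma affects neither $c$ nor any of the choices that we shall make inside $R$. The algorithm has three stages, and is stopped if it exceeds its time bound.

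\begin{enumerate}
\item[(a)] It starts with the types of the sets $T\cup xP\subseteq P^*$, where $x\in R$ and $P\in\mathcal L$. Whenever $P,P'\in\mathcal L$, $s\in S$, $P\cup sP'\subseteq P^*$, the type of $T\cup xP$ is known, and $T$ and $xsP'$ are independent over $xP$, it finds the type of $T\cup xsP'$ by Lemma~\ref{types}\eqref{glue}.

\item[(b)] The type of $T\cup xA$ determines $\Omega_x$ and $K\mathbf u_x$. Let $V$ be the set of anchored $x$ for which this type is known. The algorithm takes an unknown $\mathbf v_x\in K\mathbf u_x$ for each $x\in V$. It imposes the constraint $(\mathbf v_x,\mathbf v_{xs})\in K(\mathbf u_x,\mathbf u_{xs})$ whenever $s\in I$, both $x$ and $xs$ lie in $V$, and the type of $T\cup x(A\cup sA)$ is known. If $\mathbf v_x=h_x\mathbf u_x$, the constraint on $e=(x,y)$ says that $(h_x,h_y)\in D_e$. So the solutions form an orbit of a subgroup $\mathcal H\le\prod_{x\in V}H_x$. The algorithm finds $\mathcal H$ and one solution.

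\item[(c)] Suppose that $e=(x,xs)$ is a tame arc inside $V$, with $s\in S$, and that $\mathcal H$ projects into $D_e$. The entries of $\mathbf v_x$ and $\mathbf v_{xs}$ at $1\in A$ are two $N$-orbits whose product lies in $K(\phi(x),\phi(xs))\subseteq c(s)$. The algorithm reads off $c(s)$ and outputs it.
\end{enumerate}

Each constraint in (b) defines a subgroup of index at most $|H_x||H_y|$. So for constant $q$ the method of \cite{FHL} carries out (b) in quasipolynomial time, and the time bound is respected. If the frames are correct, then so is every value that is output. We must show that enough values are output.

Suppose that Proposition~\ref{step} fails for this algorithm, and take a sequence of counterexamples with $n\to\infty$. We pass to subsequences without further comment; constants may depend on the sequence. Arcs will be arcs of $\Cay(R,S)$.

\begin{lem}\label{expander}
There is a nonempty set $X\subseteq R$ such that
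\begin{enumerate}
\item every vertex of $X$ has at least $n^{-o(1)}d$ neighbours in $X$; and
\item\label{sparse} for every $\delta>0$ there is $\theta>0$ such that, for large $n$, each $Y\subseteq R$ with $|Y|\le n^{-\delta}|X|$ spans at most $n^{-\theta}d|Y|$ arcs.
\end{enumerate}
\end{lem}

\begin{proof}
Call a real number $\xi$ admissible if, for every $\theta>0$, infinitely many members of the sequence have a nonempty set $Y$ of size at most $n^{\xi+\theta}$ spanning at least $n^{-\theta}d|Y|$ arcs. The admissible numbers form a closed subset of $[0,\infty)$ containing $1$. Let $\xi$ be the least one. Along a subsequence we find sets of size at most $n^{\xi+o(1)}$ and average degree $n^{-o(1)}d$, and we obtain $X$ by repeatedly deleting vertices of small degree. If \eqref{sparse} failed for $\delta$, then $\xi-\delta$ would be admissible.
\end{proof}

From now on all vertices and arcs lie in $X$. A set of vertices is {\bf dense} if it has at least $n^{-o(1)}|X|$ elements. A set of arcs is {\bf dense} if it has at least $n^{-o(1)}d|X|$ elements, and {\bf negligible} if it has at most $n^{-\eta}d|X|$ elements for some constant $\eta>0$.

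\begin{defin}
Put $\lambda=2^{\sqrt\ell}$. A set $B\subseteq R$ {\bf disturbs} a vertex $x$ over $T$ if either
\begin{enumerate}
\item[(i)] $\{x\}$ and $B$ are not independent over $T$; or
\item[(ii)] on some block system of $U_T$ on $U_T\phi(x)$, the group induced by $U_T$ has order at most $2^\lambda$, and the group induced by $U_{T\cup B}$ is smaller.
\end{enumerate}
We call $T$ {\bf $\kappa$-stable} if each $B$ with $|B|\le n^\kappa$ disturbs at most $n^{-\kappa}|X|$ vertices over $T$.
\end{defin}

The next lemma is an analogue of the pinning lemma of probability theory \cite{Montanari}.

\begin{lem}\label{stable}
Let $\kappa>0$ be constant. Every subset of $R$ of size at most $n^\kappa$ lies in a $\kappa$-stable set of size at most $n^{3\kappa}$.
\end{lem}

\begin{proof}
Keep adjoining sets $B$ that violate stability, and consider a fixed vertex $x$. By Lemma~\ref{types}\eqref{drop}, (i) occurs at most $\ell^4$ times. Between these occurrences the orbit of $\phi(x)$ is constant. Let $\mathcal P$ be the common refinement of its block systems on which the current group induces a group of order at most $2^\lambda$. It is the common refinement of at most $\ell$ of them, so the group induced on $\mathcal P$ has order at most $2^{\lambda\ell}$. The system $\mathcal P$ can only become finer, which happens at most $\ell$ times, and each occurrence of (ii) at least halves the group induced on it. Hence $x$ is disturbed at most $n^{o(1)}$ times, and the process ends within $n^{\kappa+o(1)}$ steps.
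\end{proof}

Let $T$ be $\kappa$-stable and $K=U_T$. An irreducible character of $K$ is {\bf shared} by the arc $(x,y)$ if it occurs in the permutation characters on both $\Omega_x$ and $\Omega_y$.

\begin{lem}\label{tree}
There is a constant $q$ with the following property. Let $F$ be a linearly ordered set of arcs. For each $e\in F$, let $N_e$ be the kernel of a nontrivial character shared by $e$, and let $B_e\subseteq R$ have size at most $n^\kappa$. Then for all but a negligible set of $e=(x,y)\in F$, there are earlier arcs $e_1,\dots,e_q\in F$, not necessarily distinct, such that $\bigcap_iN_{e_i}\le N_e$ and no $B_{e_i}$ disturbs $x$.
\end{lem}

\begin{proof}
Let $\delta=\kappa/2$. Take $\theta\le\min\{\delta,\eps\}$ satisfying Lemma~\ref{expander}\eqref{sparse} for $\delta/3$, and put $f=n^{-\theta/2}d$, $k=\lceil4/\theta\rceil$ and $t=k+1$.

Let $F_0=F$. Call $e\in F_i$ rich at its end $v$ if, whenever at most $f$ arcs are forbidden, $N_e$ contains the intersection of the kernels of at most $2k$ earlier, unforbidden arcs of $F_i$ at $v$. Join each arc that is not rich at $v$ to the arcs in a forbidden set witnessing this. The resulting digraph has outdegree at most $f$, so at least a proportion $1/(2f+1)$ of these arcs form an independent set. Lemma~\ref{characters} applies to that set, and so only $O(fn^{1/k})=O(n^{-\theta/4}d)$ arcs fail to be rich at $v$. Let $F_{i+1}$ consist of the arcs of $F_i$ that are rich at both ends. Then $F\setminus F_t$ is negligible.

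For a vertex $x$, let $F'$ be the set of $e'\in F$ for which $B_{e'}$ disturbs $x$. By stability, $|F'|\le n^{-\delta}d|X|$ for all but $n^{-\delta}|X|$ vertices $x$; fix such an $x$. Let $Y_1$ be the set of vertices meeting more than $f$ arcs of $F'$, so that $|Y_1|\le2n^{-\delta/2}|X|$. Let $Y_{i+1}$ be the set of vertices joined to $Y_i$ by more than $f$ arcs. If $Y'\subseteq Y_{i+1}$ and $|Y'|\le|Y_i|$, then counting the arcs in $Y'\cup Y_i$ gives $f|Y'|/2\le2n^{-\theta}d|Y_i|$. Hence $|Y_{i+1}|\le4n^{-\theta/2}|Y_i|$ for each $i$, and $Y_t=\emptyset$.

We claim that if $e\in F_i$ has an end $v\notin Y_i$, then $N_e$ contains the intersection of the kernels of at most $(2k)^i$ earlier arcs of $F\setminus F'$. For $i=1$, forbid the arcs of $F'$ at $v$. For $i>1$, forbid the arcs joining $v$ to $Y_{i-1}$ and use induction. The lemma follows with $q=(2k)^t$.
\end{proof}

The last step of the next proof is a familiar commutator argument for subdirect products; see for example \cite{BM}.

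\begin{prop}\label{rigid}
With $T$ and $q$ as above, all but a negligible set of arcs are tame.
\end{prop}

\begin{proof}
For a character shared by $e=(x,y)$ with kernel $N_e$, put $L_e=K/N_e$. This group acts faithfully and transitively on the set $\Delta_e$ of $N_e$-orbits in $\Omega_x$. Let $\mu=\ell(5\ell)^q$. We show that, in each of three cases, the set $F$ of arcs sharing a character of the stated kind is negligible. To do so we choose one such character and a set $B_e$ for each $e\in F$, and show that no arc satisfies the conclusion of Lemma~\ref{tree}. Write $K_i=U_{T\cup B_{e_i}}$.

\medskip\noindent{\bf Case 1.} {\it $L_e$ is not nilpotent.}

Take $B_e=\{x\}$. A noncentral chief factor above $N_e$ also occurs above some $N_{e_i}$. It therefore occurs above the cores of both $U_{T\cup\{x\}}$ and $K_i$. The product of these two subgroups is $K$, and this contradicts Lemma~\ref{central}.

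\medskip\noindent{\bf Case 2.} {\it $L_e$ is nilpotent of order greater than $2^\mu$.}

Let $j(e)$ be the largest $j$ with $|\gamma_j(L_e)|>2^\mu$, and order $F$ so that $j(e)$ is nondecreasing. By Lemma~\ref{base}, the group $\gamma_{j(e)}(L_e)$ has a base in $\Delta_e$ of size at most $5\ell\mu$, and hence a generating set of size at most $5\ell^2\mu$. Let $\phi(B_e)$ contain one point from each member of this base and of its images under these generators. An element of $L_e$ fixing all these members commutes with the generators. So $U_{T\cup B_e}$ centralises $\gamma_{j(e)}(L_e)$.

Put $M=\gamma_{j(e)}(K)$. Since $j(e_i)\le j(e)$, we have $[M,K_i]\le N_{e_i}$. Therefore
\[
[M,K_1,\dots,K_q]\le N_{e_1}\cap\dots\cap N_{e_q}\le N_e.
\]
Each $K_i$ is transitive on $\Omega_x$, because $B_{e_i}$ does not disturb $x$. Applying Lemma~\ref{base} $q$ times gives $|\gamma_{j(e)}(L_e)|\le2^\mu$, a contradiction.

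\medskip\noindent{\bf Case 3.} {\it $|L_e|\le2^\mu$ and $\gamma_q(L_e)\ne1$.}

Let $\phi(B_e)$ represent a base of $L_e$ of size at most $\mu$, so that $K_i\le N_{e_i}$. As $\mu\le\lambda$ and $B_{e_i}$ does not disturb $x$, we have $N_{e_i}N_e=K$. Then $\gamma_q(K)\le[N_{e_1},\dots,N_{e_q}]N_e=N_e$, a contradiction.

\medskip
Thus, outside a negligible set of arcs $(x,y)$, all shared characters are trivial on $N=\gamma_q(K)$. The incidence matrix of a $K$-orbit on $\Omega_x\times\Omega_y$ is a homomorphism between the two permutation modules. Its image, and that of its transpose, involve only shared characters and so are fixed pointwise by $N$. Hence the arc is tame.
\end{proof}

We next find one set $A$ that anchors many vertices at once.

\begin{lem}\label{anchor}
For each constant $\eta>0$ we can choose a constant $q$ and sets $T$ and $A$, with $|T|\le n^\eta$ and $|A|=O(n^\eps)$, such that the tame arcs with both ends anchored form a dense set.
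\end{lem}

\begin{proof}
For $P\subseteq R$ let $\Lambda_x(P)=\{z\in R:\phi(xz)\in U_P\phi(x)\}$. This set depends only on $x^{-1}P$. Put $u=\lceil4/\eps\rceil$ and $\kappa_i=3^{i-u}\eta$. By Lemma~\ref{stable} there are sets $\emptyset=T_0\subseteq\dots\subseteq T_u$ such that $|T_i|\le n^{\kappa_i}$ and $T_{i+1}$ is $\kappa_i$-stable. For each arc $(x,y)$ there is an $i<u$ such that $|\Lambda_x(T_i)||\Lambda_y(T_i)|$ falls by a factor of at most $n^{\eps/2}$ on passing to $T_{i+1}$. Choose a dense set $F$ of arcs on which $i$ is constant, and on which each of $|\Lambda_x(T_i)|$ and $|\Lambda_y(T_i)|$ varies by a factor of at most $2$. Write $T=T_{i+1}$, $T'=T_i$ and $\kappa=\kappa_i$. By Proposition~\ref{rigid}, we can choose $q$ and assume that the arcs of $F$ are tame.

There are at least $|F|^2/d\ge n^{-o(1)}d|X|^2$ pairs of arcs $(x,xs),(x',x's)\in F$ with the same label. Such a pair is determined by $w=xx'^{-1}$ and its first arc, which lies inside $X\cap wX$. Note that $\sum_w|X\cap wX|=|X|^2$. By Lemma~\ref{expander}\eqref{sparse}, the elements $w$ with $|X\cap wX|\le n^{-\kappa/2}|X|$ account for at most $n^{-\theta}d|X|^2$ pairs, for some constant $\theta>0$. There are at most $n^{\kappa/2}|X|$ other elements $w$, and by stability they account for at most $n^{-\kappa/2}d|X|^2$ pairs in which $wT'$ disturbs $x$ or $xs$, up to a factor $2$. For each remaining pair we have
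\[
\Lambda_x(T)=\Lambda_x(T\cup wT')\subseteq\Lambda_x(wT')=\Lambda_{x'}(T'),
\]
and likewise $\Lambda_{xs}(T)\subseteq\Lambda_{x's}(T')$.

Fixing a suitable $x'$, we obtain a dense subset of $F$ and a set $\Lambda^-$ such that every tail $x$ of this subset satisfies $\Lambda_x(T)\subseteq\Lambda^-$ and $|\Lambda_x(T)|\ge n^{-\eps/2}|\Lambda^-|/2$. Repeating the argument on this subset, with $x's$ fixed instead, gives a dense subset and a set $\Lambda^+$ that does the same for the heads.

Let $A$ consist of $1$ and $\lceil n^\eps\rceil$ random elements from each of $\Lambda^-$ and $\Lambda^+$. The support of a nonidentity $h\in H_x$ meets every translate of a base, so it covers a proportion at least $1/\log|H_x|$ of the domain. If $x$ is an end of one of our arcs, then $h$ fixes $\mathbf u_x$ with probability at most $\exp(-n^{\eps/2-o(1)})$. The number of pairs $(x,h)$ is quasipolynomial, so some choice of $A$ anchors all these ends.
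\end{proof}

Fix $\theta\le\eps$ satisfying Lemma~\ref{expander}\eqref{sparse} for $\delta=\eps$. Put $m=\lceil2/\theta\rceil$ and $\eta=\eps/(3m)$, and take $q$, $T$ and $A$ from Lemma~\ref{anchor}. We now show that stage (a) reaches many vertices.

\begin{lem}\label{spread}
Let $P\subseteq R$ and let $Z$ be a dense set of vertices. By adding $O(n^{3\eps}|P|)$ elements to $P^*$, and $m+1$ sets of size at most $n^\eps|P|$ to $\mathcal L$, we can ensure that stage {\rm(a)} finds the type of $T\cup xP$ for at least half of the vertices $x\in Z$.
\end{lem}

\begin{proof}
Put $P_m=P$. Given $P_i$, construct $P_{i-1}$ from the empty set as follows. Call an arc $(x,xs)$ {\bf $i$-good} if $x^{-1}T$ and $sP_i$ are independent over $P_{i-1}$. As long as some label $s$ has more than $n^{-\eta}|X|$ arcs that are not $i$-good, adjoin $sP_i$ to $P_{i-1}$. Each such step lowers $\sum_x\len(x^{-1}T/P_{i-1})$ by more than $n^{-\eta}|X|$. By Lemma~\ref{types}\eqref{drop} we finish with $|P_{i-1}|\le n^\eta|T|\ell^4|P_i|\le n^{\eps/m}|P_i|$, and the arcs that are not $i$-good then form a negligible set. Add $P_0,\dots,P_m$ to $\mathcal L$.

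Put $Z_m=Z$. Working backwards, we find dense sets $Z_{i-1}$ in which every vertex sends at least $n^{-o(1)}d$ $i$-good arcs into $Z_i$. Let $b=\lfloor n^{-\eps}|X|/2\rfloor$, which is large because $d\ge n^{2\eps}$. We construct $Y_i\subseteq Z_i$ of size $\min\{b,\lceil n^{\theta/2}\rceil^i\}$, starting with any $Y_0=\{x_0\}$, so that $Y_i$ is reached from $Y_{i-1}$ by $i$-good arcs using at most $n^\eps$ labels.

Suppose that the labels chosen so far reach a set $Y\subseteq Z_i$ that is still too small. By the choice of $\theta$, the number of arcs from $Y_{i-1}$ to $Y$ is at most
\[
n^{-\theta}d(|Y|+|Y_{i-1}|)\le3n^{-\theta/2}d|Y_{i-1}|.
\]
Hence one further label reaches at least $n^{-o(1)}|Y_{i-1}|$ new vertices of $Z_i$. So $n^{\theta/2+o(1)}\le n^\eps$ labels suffice.

Add to $P^*$ the set $x_0P_0$, and the set $P_{i-1}\cup sP_i$ for each label $s$ used at step $i$. These contain $O(n^{2\eps}|P|)$ elements. Stage (a) then finds the type of $T\cup xP_i$ for all $x\in Y_i$, and $|Y_m|=b$. Repeat this with the part of $Z$ not yet reached. After $O(n^\eps)$ repetitions, half of $Z$ has been reached.
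\end{proof}

The estimates in this proof depend on $Z$ only through a lower bound for $|Z|/|X|$, so the lemma may be applied to many sets at once.

\begin{proof}[Proof of Proposition~\ref{step}]
Let $F$ be the dense set of arcs from Lemma~\ref{anchor}. Apply Lemma~\ref{spread} with $P=A$, first to the vertices that are tails of at least $|F|/(2|X|)$ arcs, and then similarly to the heads of the arcs whose tails were reached. This leaves a dense set of tame arcs inside $V$. We may also assume that no vertex is both a tail and a head, so that each label forms a matching. There is a set $S'$ of at least $n^{-o(1)}d$ labels, each of which occurs on at least $n^{-o(1)}|X|$ of these arcs. For each $s\in S'$, Lemma~\ref{spread} with $P=A\cup sA$ provides a set $F_s$ containing at least half of the arcs with label $s$, whose constraints become available in stage (b) at a cost of $O(n^{4\eps})$ elements of $P^*$. We pay this cost only for $s\in I$.

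For $J\subseteq S'$, let $\mathcal H_J$ be the group of all $h\in\prod_{x\in X}H_x$ that project into $D_e$ for every $e\in\bigcup_{s\in J}F_s$. Say that $J$ {\bf settles} $s$ if $\mathcal H_J$ projects into $D_e$ for some $e\in F_s$. If $I$ settles $s$, then stage (c) outputs $c(s)$.

Let $k=\lceil n^\eps\rceil$ and $|J|=k$. Suppose that $s\in J$ is not settled by $J\setminus\{s\}$. Then each arc of $F_s$ defines a proper subgroup of $\mathcal H_{J\setminus\{s\}}$, so some $h^s$ in this group violates the constraints on a set $E_s$ containing at least half of $F_s$. The matchings $E_s$ and the elements $h^s$ satisfy the hypotheses of Proposition~\ref{redundant}. Since $|E_s|\ge n^{-o(1)}|X|$, there are at most $n^{o(1)}<k/2$ such labels $s$ in $J$.

Averaging over $J$, some set $I$ of size $k-1$ settles at least half of $S'$, and $|S'|/2\ge n^{-\eps}d$. The set $P^*$ and the sets in $\mathcal L$ have $O(n^{5\eps})$ elements in all, so by Lemma~\ref{conjugate} the string has length at most $n^{6\eps}$. Thus the late members of our sequence are not counterexamples after all.
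\end{proof}

\begin{thrm}\label{main}
For every $\eps>0$ there is an algorithm which, given a transitive group $G$ of degree $n$ and a group $R$ of order $n$, produces in time $O(2^{n^\eps})$ a list of functions that includes the colouring of every regular embedding of $R$ in $G$.
\end{thrm}

\begin{proof}
Bounded values of $n$ are handled by exhaustive search. Otherwise start with $S=R\setminus\{1\}$, apply Proposition~\ref{step}, and remove from $S$ the elements whose colours were output, together with their inverses. Note that $c(s)$ determines $c(s^{-1})$. For any given regular embedding, a suitable sequence of at most $n^\eps\ell$ strings exhausts $S$. Trying all such sequences takes time $O(2^{n^{8\eps}})$, and $\eps$ is arbitrary.
\end{proof}

\section{Applications}

We regard graphs as digraphs. The first application treats the problem posed in \cite{NP,Ryabov}, for all groups.

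\begin{cor}\label{representations}
Let $\eps>0$. Given a digraph $\Gamma$ and a group $R$, both of order $n$, one can list in time $O(2^{n^\eps})$ all sets $C\subseteq R$ with $\Cay(R,C)\cong\Gamma$.
\end{cor}

\begin{proof}
Compute $G=\Aut(\Gamma)$ in quasipolynomial time \cite{Babai2016}; we may assume that it is transitive. An isomorphism $\phi\colon\Cay(R,C)\to\Gamma$ turns left multiplication into a regular embedding, and $C$ is the set of those $s$ for which $c(s)$ consists of arcs of $\Gamma$. So Theorem~\ref{main}, with $\eps/2$ in place of $\eps$, gives a list that includes every such $C$. Test each candidate using \cite{Babai2016} again.
\end{proof}

\begin{cor}\label{recognition}
For every $\eps>0$, one can decide in time $O(2^{n^\eps})$ whether a digraph of order $n$ is a Cayley digraph. Consequently the Cayley graph recognition problem is not NP-complete, unless every problem in NP can be solved in time $O(2^{n^\eps})$ for every $\eps>0$, in which case the Exponential Time Hypothesis fails.
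\end{cor}

\begin{proof}
By Corollary~\ref{representations}, it suffices to list the groups of order $n$, possibly with repetitions, in quasipolynomial time. Each is built in at most $\ell$ steps, by extending a group $M$ by a simple group $Q$, and the simple groups are known. The number of homomorphisms $Q\to{\rm Out}(M)$ is quasipolynomial. For each of them the extensions, if there are any, are parametrised by $H^2(Q,Z(M))$ and are found by linear algebra. Restriction to Sylow subgroups shows that $|H^2(Q,Z(M))|\le n^{\ell^2}$, since a group of order $p^a$ has a presentation with at most $a^2$ relators.

The second statement holds because the class of problems that can be solved in time $O(2^{n^\eps})$ for every $\eps>0$ is closed under polynomial reductions.
\end{proof}

\begin{cor}\label{classes}
A $2$-closed group of degree $n$ has at most $2^{n^{o(1)}}$ conjugacy classes of regular subgroups.
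\end{cor}

\begin{proof}
If two regular embeddings of $R$ in $G$ have the same colouring, then the permutation $\phi'\phi^{-1}$ preserves every orbital. So it lies in $G$, and it conjugates one regular subgroup to the other. Now apply Theorem~\ref{main} to each of the quasipolynomially many groups $R$ of order $n$.
\end{proof}

\section{On Groups that are not 2-closed}\label{sec:notclosed}

The bound in Theorem~\ref{cyclic} holds for all permutation groups. We finish by showing that Corollary~\ref{classes} has no such extension, even for elementary abelian subgroups.

\begin{prop}
Let $n=2^{k+1}$ with $k\ge2$. There is a transitive group of degree $n$ with $2^{\Omega(n/\sqrt{\log n})}$ conjugacy classes of regular elementary abelian subgroups.
\end{prop}

\begin{proof}
Let $M_r$ be the space of polynomial functions $\F_2^k\to\F_2$ of degree at most $r$, and take $r=\lfloor k/2\rfloor$. For a function $f$, let $\sigma_f$ be the permutation $(v,t)\mapsto(v,t+f(v))$ of $\F_2^k\times\F_2$. Let $R$ be the group of translations, and let $G=\{\sigma_h:h\in M_r\}R$.

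For $f\in M_{r+1}$, the differences $f(v+a)-f(v)$ lie in $M_r$, so $R_f=\sigma_fR\sigma_f^{-1}$ is a regular subgroup of $G$. Moreover $G=\{\sigma_h:h\in M_r\}R_f$, so the conjugates of $R_f$ in $G$ are the groups $R_{f+h}$ with $h\in M_r$. Finally, $R_f=R_{f'}$ exactly when $f-f'\in M_1$. Hence the groups $R_f$ fall into $|M_{r+1}/M_r|=2^{\binom{k}{r+1}}$ conjugacy classes.
\end{proof}

\end{document}
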